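\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ee}{\varepsilon}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tim}{\widehat{\otimes}}

\begin{document}

\title{Unit balls of $c_0$, $C(K)$, and $\ell_p$-sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be $c_0$ or a non-zero Banach space isomorphic to $\ell_p(X)$ for some $1\leqslant p<\infty$. We prove that the unit ball $B_X$ is uniformly homeomorphic to the unit sphere of $X$, and that $B_{X\oplus Y}$ is uniformly homeomorphic to $B_X$ if and only if $B_Y$ is a uniform retract of $B_X$. In particular, all separable, infinite dimensional $C(K)$ spaces have uniformly homeomorphic unit balls, and the ball of Hilbert space is uniformly homeomorphic to its sphere. In a space with a complemented copy of $c_0$, such as a projective tensor power of $c_0$, the ball and the sphere are Lipschitz equivalent.
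\end{abstract}

\maketitle

\section{Introduction}

Spaces built from $c_0$ are usually told apart by their asymptotic structure. The Szlenk index classifies the separable $C(K)$ spaces up to isomorphism \cite{S}. Following work of Causey, Galego, and Samuel \cite{CGS}, Causey and Dilworth \cite{CD} used this index and its refinements to separate the projective tensor powers $\tim_\pi^n c_0$. Some of this information survives when the linear structure is discarded. For example, a $C(K)$ space which is uniformly homeomorphic to $c_0$ is isomorphic to $c_0$ \cite{JLS}, and the condition $Sz(X)\leqslant\omega$ is invariant under uniform homeomorphisms \cite{GKL}. We refer to \cite{BaL} for a recent account.

In this paper, we ask what remains when only the unit ball is kept. Much is known about the ball of Hilbert space. By theorems of Odell and Schlumprecht \cite{OS} and Chaatit \cite{Ch}, it is uniformly homeomorphic to the ball of every separable, infinite dimensional Banach lattice of finite cotype. The ball of $c_0$ lies outside this class \cite{En}; see also the recent paper \cite{CCW}. Kalton \cite{Ka} obtained further equivalences between balls from quotient maps with uniformly continuous sections. That method splits a space into a subspace and a quotient, so it does not lead from $c_0$ to a space of larger Szlenk index. To our knowledge, it has been unknown whether the balls of $c_0$ and $C[0,1]$ are uniformly homeomorphic.

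This question turns out to be tied to another. Klee \cite{K1} proved that the closed ball of $\ell_2$ is homeomorphic to its sphere, and Benyamini and Sternfeld \cite{BS} proved that the sphere of every infinite dimensional space is a Lipschitz retract of the ball. It is an old problem whether the two sets are Lipschitz, or at least uniformly, equivalent; see \cite[Chapter 9]{BL} and \cite{N}. We know of no infinite dimensional space for which it had been decided.

Our main theorem answers the first question, and the uniform version of the second for $c_0$, $\ell_p$ and $L_p$. Uniform retracts and absolute uniform retracts are defined in Section~\ref{sec:unif}.

\begin{theorem}\label{m1}
Let $X$ be $c_0$ or a non-zero Banach space isomorphic to $\ell_p(X)$ for some $1\leqslant p<\infty$.
\begin{enumerate}[label=(\roman*)]
\item $B_X$ is uniformly homeomorphic to $S_X$.
\item For any Banach space $Y$, $B_{X\oplus Y}$ is uniformly homeomorphic to $B_X$ if and only if $B_Y$ is a uniform retract of $B_X$.
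\end{enumerate}
\end{theorem}

For $X=c_0$, we obtain the following characterization.

\begin{corollary}\label{m2}
Let $Y$ be a separable Banach space containing an isomorph of $c_0$. Then $B_Y$ is uniformly homeomorphic to $B_{c_0}$ if and only if $B_Y$ is an absolute uniform retract. In particular, the unit balls of $c_0$, $c_0\oplus\ell_1$, $c_0\oplus \ell_2$, and $C(K)$ for any infinite, compact, metrizable $K$ are all uniformly homeomorphic.
\end{corollary}

Thus, even among $C(K)$ spaces, the ball remembers neither the Szlenk index nor whether the dual is separable. In the presence of $c_0$, the first part of Theorem~\ref{m1} also holds in the Lipschitz category.

\begin{theorem}\label{m3}
The space $c_0$ is Lipschitz equivalent to its positive cone. If $X$ contains a complemented isomorph of $c_0$, then $B_X$ is Lipschitz equivalent to $S_X$. In particular, this holds for $X=\tim_\pi^n c_0$ for every $n\in\nn$.
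\end{theorem}

Theorem~\ref{m1}$(ii)$ is a uniform analogue of Toru\'nczyk's factor theorem \cite{T1}. The idea of the proof is that the tail of a vector in $c_0$ or in an $\ell_1$-sum can be overwritten, at small cost, with an arbitrary point of a ball, in such a way that this point can be read back uniformly continuously. We turn these embeddings into homeomorphisms by methods from infinite dimensional topology: Klee's extension trick \cite{K2}, Bing's shrinking criterion \cite{Bi}, and the strategy of first shrinking over a thin set, used by Toru\'nczyk and Edwards \cite{T2,E}. Those arguments rely on compactness or on control by open covers, and we replace them with explicit moves. Theorem~\ref{m3} is independent of the rest, and uses a discrete form of Pitman's transformation of Brownian paths \cite{P}.

We do not decide whether the ball and the sphere of $\ell_2$ are Lipschitz equivalent, nor whether the balls of the different tensor powers of $c_0$ are uniformly homeomorphic. The consequences for tensor products that we do obtain are in Section~\ref{sec:main}.

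\section{Uniform homeomorphisms}\label{sec:unif}

The scalars are real. We write $B_X$ for the closed unit ball and $S_X$ for the unit sphere of $X$. For $x\in X$, we let $\widehat{x}=x/\|x\|$, with $\widehat 0=0$, and $[x]=x/\max\{1,\|x\|\}$. We will often use the inequality
\begin{equation}\label{rad}
\|\widehat x-\widehat y\|\leqslant \frac{2\|x-y\|}{\max\{\|x\|,\|y\|\}}\qquad (x,y\neq 0).
\end{equation}
It shows that $x\mapsto [x]$ is Lipschitz, and that isomorphic spaces have Lipschitz equivalent balls and Lipschitz equivalent spheres.

Finite products of metric spaces carry the maximum metric, and $B_X^\nn$ carries the complete metric $\sup_n 2^{-n}\|x_n-y_n\|$. The distance between two maps is the uniform distance. We write $M\sim N$ if $M$ and $N$ are uniformly homeomorphic, so that $B_{X\oplus Y}\sim B_X\times B_Y$. We let $\HH(M)$ denote the group of uniform homeomorphisms of $M$ onto itself.

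We say $M$ is a \emph{uniform retract} of $N$ if there are uniformly continuous maps $e:M\to N$ and $r:N\to M$ such that $re$ is the identity. A bounded metric space $M$ is an \emph{absolute uniform retract} (or \emph{AUR}) if every uniformly continuous map from a subset of a metric space into $M$ has a uniformly continuous extension to the whole space. This property passes to uniform retracts and to finite products.

We begin with four known facts.

\begin{proposition}\label{known}
\begin{enumerate}[label=(\roman*)]
\item If $Y$ is superreflexive, $Y=c_0$, or $Y=C(K)$ with $K$ compact and metrizable, then $B_Y$ is an AUR.
\item If $Y$ is separable, then $B_Y$ is an AUR if and only if it is a uniform retract of $B_{c_0}$.
\item If $Y$ is infinite dimensional, there is a Lipschitz retraction of $B_Y$ onto $S_Y$.
\item For any $Y$ and $1\leqslant p<\infty$, $B_{\ell_p(Y)}\sim B_{\ell_1(Y)}$ and $S_{\ell_p(Y)}\sim S_{\ell_1(Y)}$.
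\end{enumerate}
\end{proposition}

\begin{proof}
$(i)$ By results of Lindenstrauss \cite{L} (see \cite[Chapter 1]{BL}), each of these balls is a uniform retract of the ball of some $\ell_\infty(\Gamma)$. The latter is an AUR by McShane's extension formula.

$(ii)$ By Aharoni's theorem \cite{A}, there is a bi-Lipschitz embedding $e:B_Y\to B_{c_0}$. If $B_Y$ is an AUR, we extend $e^{-1}$. The converse follows from $(i)$.

$(iii)$ This is the theorem of \cite{BS}.

$(iv)$ We use the Mazur map. Let $m(v)=\|v\|^{p-1}v$ for $v\in Y$. By \eqref{rad}, there is a constant $C_p$ such that
\[C_p^{-1}\|v-w\|^p\leqslant \|m(v)-m(w)\|\leqslant C_p\max\{\|v\|,\|w\|\}^{p-1}\|v-w\|.\]
By H\"older's inequality, $(y_n)\mapsto (m(y_n))$ is a uniform homeomorphism between the balls, and it carries sphere onto sphere.
\end{proof}

We say $f:E\to M$ is an $\ee$-\emph{map} if there exists $\delta>0$ such that $d(f(a),f(b))\leqslant\delta$ implies $d(a,b)\leqslant \ee$. The next lemma is the uniform version of Bing's criterion.

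\begin{lemma}\label{bing}
Let $\pi:E\to M$ be a uniformly continuous surjection between complete metric spaces. Suppose that for every $\ee>0$ there exists $h\in\HH(E)$ such that $d(\pi h,\pi)\leqslant \ee$ and $\pi h$ is an $\ee$-map. Then $E\sim M$.
\end{lemma}

\begin{proof}
Let $H_0$ be the identity. Given $H_{n-1}\in \HH(E)$, apply the hypothesis with some $\ee_n>0$ and let $H_n=hH_{n-1}$. Then $d(\pi H_n,\pi H_{n-1})\leqslant \ee_n$. Since $H_{n-1}^{-1}$ is uniformly continuous, $\pi H_n$ is a $1/n$-map if $\ee_n$ is small enough. Let $\delta_n$ witness this. We can choose the numbers $\ee_n$ successively so that $\sum_{i>n}\ee_i\leqslant \delta_n/3$ for all $n$.

Then $\pi H_n$ converges uniformly to a uniformly continuous map $f$, and $d(f(a),f(b))\leqslant \delta_n/3$ implies $d(a,b)\leqslant 1/n$. Hence $f$ is a uniform homeomorphism onto its range. The range is closed because $E$ is complete, and dense because each $\pi H_n$ is onto.
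\end{proof}

A family $(g_t)_{t\in P}$ of bijections of $M$, indexed by a metric space $P$, is called \emph{uniform} if $(t,v)\mapsto (t,g_t(v))$ belongs to $\HH(P\times M)$. Uniform families are stable under composition and under uniformly continuous changes of parameter. For a Banach space $Y$ and $a\in Y$ with $\|a\|<1$, define
\[T_a(v)=\|v\|\,\frac{v+\|v\|a}{\bigl\|v+\|v\|a\bigr\|},\qquad T_a(0)=0,\qquad D_a(v)=v+(1-\|v\|)a\qquad (v\in B_Y).\]

\begin{lemma}\label{moves}
\begin{enumerate}[label=(\roman*)]
\item For $0<c<1$, $(T_a)_{a\in cB_Y}$ and $(D_a)_{a\in cB_Y}$ are uniform families of bijections of $B_Y$. Each $T_a$ is positively homogeneous and preserves the norm.
\item If $Y$ is infinite dimensional, there exist $o\in S_Y$ and a uniform family $(G_y)_{y\in B_Y}$ of positively homogeneous, norm preserving bijections of $B_Y$ such that $G_0$ is the identity and $G_y(y)=o$ for all $y\in S_Y$.
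\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ The maps $v\mapsto v+\|v\|a$ and $v\mapsto v+(1-\|v\|)_+a$ differ from the identity of $Y$ by $c$-Lipschitz maps. They are therefore bijections of $Y$ with $(1-c)^{-1}$-Lipschitz inverses. On bounded sets, they and their inverses are also Lipschitz in $a$. The second map is the identity outside $B_Y$, so it restricts to the bijection $D_a$ of $B_Y$. The first is positively homogeneous, and $T_a$ and $T_a^{-1}$ are obtained from it and its inverse by restoring the norm. We finish with \eqref{rad}.

$(ii)$ Let $\rho:B_Y\to S_Y$ be a Lipschitz retraction, let $o=\rho(0)$, and fix an integer $m\geqslant 2\operatorname{Lip}(\rho)$. For $y\in B_Y$ and $0\leqslant i\leqslant m$, put $v_i=\rho((1-i/m)y)$. Then $\|v_i-v_{i-1}\|\leqslant 1/2$ and $T_{v_i-v_{i-1}}(v_{i-1})=v_i$. We take
\[G_y=T_{v_m-v_{m-1}}\circ\cdots\circ T_{v_1-v_0}.\qedhere\]
\end{proof}

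\section{Tails}\label{sec:tails}

We call a non-zero Banach space $X$ \emph{standard} if there is a space $U$ isomorphic to $X$ such that, with $Z=U\oplus_\infty U$, either
\[X=\ell_1(\rr\oplus_\infty Z),\qquad\text{or}\qquad U=c_0\ \text{ and }\ X=c_0(\rr\oplus_\infty Z).\]
Such a space is isomorphic to its square. In Sections~\ref{sec:tails}--\ref{sec:sphere}, we fix a standard space $X$ together with $U$ and $Z$.

For $w\in Z$, define an operator $L_w$ on $X$ by
\[L_w\bigl((a_n,z_n)_{n=1}^\infty\bigr)=(a_n,z_n+a_nw)_{n=1}^\infty.\]
Then $L_w^{-1}=L_{-w}$ and $\|L_w-L_{w'}\|\leqslant \|w-w'\|$. It follows that the maps $\widehat{L}_w(x)=L_wx/\|L_wx\|$, $w\in B_Z$, form a uniform family of bijections of $S_X$, and $\|\widehat L_w(x)-x\|\leqslant 2\|w\|$.

\begin{lemma}\label{tail}
For $0<\ee<1/3$, there exist uniformly continuous maps $u:S_X\times B_Z\to S_X$ and $R:S_X\to B_Z$ such that
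\[\|u(x,z)-x\|\leqslant 3\ee\qquad\text{and}\qquad R\bigl(\widehat L_w(u(x,z))\bigr)=z+w\]
whenever $x\in S_X$ and $z,w,z+w\in B_Z$.
\end{lemma}

\begin{proof}
For $x=(x_n)\in X$, let $\tau_n(x)=\|(x_n,x_{n+1},\ldots)\|$. For $z\in B_Z$ and $s>0$, we say $x$ \emph{ends with $z$ at level $s$} if there is a $k$ such that $\tau_k(x)\geqslant s$ and $x_n$ is a non-negative multiple of $(1,z)$ for every $n\geqslant k$.

Suppose that $x\in S_X$ ends with $z$ at level $\ee$ and $w,z+w\in B_Z$. Since $\|(1,z)\|=\|(1,z+w)\|=1$ and $\|L_w\|\leqslant 2$, the vector $\widehat L_w(x)$ ends with $z+w$ at level $\ee/2$. It is therefore enough to find uniformly continuous $u$ and $R$ such that
\begin{enumerate}[label=(\alph*)]
\item $\|u(x,z)-x\|\leqslant 3\ee$ and $u(x,z)$ ends with $z$ at level $\ee$,
\item $R(x)=z$ whenever $x\in S_X$ ends with $z$ at level $\ee/2$.
\end{enumerate}

We first treat the $\ell_1$-sum. For $0<s<1$, let
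\[\nu^s_n(x)=\min\{\|x_n\|,(s-\tau_{n+1}(x))_+\},\qquad t^s(x)=(\nu_n^s(x)\widehat{x_n})_{n=1}^\infty.\]
Then $\sum_n\nu^s_n(x)=\min\{s,\|x\|\}$, and $t^s(x)$ is the last portion of $x$ having this norm. If one of the numbers $\|x_j\|$ is increased by $\Delta$, then $\nu^s_j$ increases by at most $\Delta$, no other $\nu_n^s$ increases, and the sum does not decrease. So the sequence $\nu^s$ changes by at most $2\Delta$ in $\ell_1$. Changing one coordinate at a time and using Fatou's lemma, we see that $\nu^s:X\to\ell_1$ is $2$-Lipschitz. Since $\nu_n^s(x)\leqslant\|x_n\|$, it follows from \eqref{rad} that $t^s$ is $4$-Lipschitz.

With $\nu^\ee_0=0$, define the Lipschitz map
\[u(x,z)=x-t^\ee(x)+\bigl(\nu^\ee_{n-1}(x)(1,z)\bigr)_{n=1}^\infty.\]
Let $k$ be the least index with $\nu_k^\ee(x)>0$. Then $x-t^\ee(x)$ has norm $1-\ee$ and is supported on $\{1,\ldots,k\}$. The last term has norm $\ee$ and is supported after $k$. Thus $u(x,z)\in S_X$ and (a) holds. Let $R(x)$ be the $Z$-component of $\frac2\ee\sum_n t^{\ee/2}(x)_n$. If $x$ ends with $z$ at level $\ee/2$, this vector is $(1,z)$, which gives (b).

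We now treat the $c_0$-sum. With $\tau_0=1$, put
\[\lambda_n=\min\{1,(\tau_n/\ee-2)_+\},\qquad \nu_n=\min\{\ee,\tau_{n-1},(2\ee-\tau_n)_+\},\]
and define the Lipschitz map
\[u(x,z)=\bigl(\lambda_n(x)x_n+\nu_n(x)(1,z)\bigr)_{n=1}^\infty.\]
Note that $\nu_n(x)\to0$ and $\lambda_n\nu_n=0$. Coordinates with $\tau_n(x)\geqslant 3\ee$ are unchanged. The others have norm less than $3\ee$ both before and after, and change by at most $3\ee$. In particular, $u(x,z)\in S_X$. If $k$ is the least index with $\tau_k(x)\leqslant\ee$, then $\nu_k(x)=\ee$ and $\lambda_n(x)=0$ for all $n\geqslant k$. This gives (a).

Suppose that $x,x'\in S_X$ end with $z,z'$ at level $\ee/2$, as witnessed by $k\leqslant k'$. There is an $n\geqslant k'$ such that $x_n'=a'(1,z')$ with $a'\geqslant \ee/2$, and $x_n=a(1,z)$ for some $a$. Hence
\[\frac\ee2\|z-z'\|\leqslant \|az-a'z'\|+|a-a'|\leqslant 2\|x-x'\|.\]
Thus (b) defines a Lipschitz map on a subset of $S_X$. Since $Z$ is isometric to $c_0$, Proposition~\ref{known}$(i)$ extends this map to $S_X$.
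\end{proof}

\section{The absorption theorem}

In the next two lemmas, $Y$ is a non-zero Banach space such that $B_Y$ is a uniform retract of $B_X$, and $\pi$ denotes the projection of a product onto its first factor $S_X$. For $1\leqslant q<\infty$, put
\[V=Y\oplus_q X,\qquad E=S_X\times B_V,\qquad A=\{(x,y,0):x\in S_X,\ y\in S_Y\}\subset E.\]
We first perturb $\pi$ to a map which detects whether a point is close to $A$, and which determines $y$ on $A$.

\begin{lemma}\label{thin}
For $0<\ee<1/3$, there exist a sequence $(h_i)\subset\HH(E)$ such that $\pi h_i$ converges uniformly to a map $f:E\to S_X$, and a uniformly continuous $\omega:S_X\to 2B_Y$, such that
\begin{enumerate}[label=(\roman*)]
\item $d(f,\pi)\leqslant 7\ee$,
\item $\omega(f(x,y,0))=y$ for all $(x,y,0)\in A$,
\item for every $\gamma>0$ there exists $\delta>0$ such that $d(f(a),f(A))<\delta$ implies $d(a,A)\leqslant \gamma$.
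\end{enumerate}
\end{lemma}

\begin{proof}
The ball $B_V$ is a uniform retract of $B_X\times B_X\sim B_U$. Fix uniformly continuous maps $e:B_V\to B_U$ and $r:B_U\to B_V$ such that $re$ is the identity. Let $u$ and $R=(R_1,R_2)$ be given by Lemma~\ref{tail}, where $B_Z=B_U\times B_U$. Let $o\in S_V$ and $(G_v)_{v\in B_V}$ be given by Lemma~\ref{moves}$(ii)$.

\emph{Step 1: Moving $A$.} Let $\kappa=(1+2^{-q})^{-1/q}\geqslant 1/2$. For $x\in S_X$ and $y\in S_Y$, put
\[j(x,y)=\kappa(y,x/2)\in S_V,\qquad c(x,y)=u\bigl(x,(e(j(x,y)),0)\bigr)\in S_X,\]
and let $C$ be the range of $c$. For $b=(y,w)\in B_V$, let
\[\psi(b)=\min\{1,4\|w\|\}\bigl(u(\widehat w,(e(b),0))-\widehat w\bigr),\]
with $\psi(b)=0$ if $w=0$. Then $\psi$ is uniformly continuous, $\|\psi(b)\|\leqslant 3\ee<1$, and $\psi(j(x,y))=c(x,y)-x$. By Lemma~\ref{moves}, the maps
\[k_1(x,b)=(x,T_{(0,x/2)}(b)),\quad k_2(x,b)=(T_{\psi(b)}(x),b),\quad k_3(x,b)=(x,G_{r(R_1(x))}(b))\]
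belong to $\HH(E)$. Since $r(R_1(c(x,y)))=j(x,y)$, they act successively on $A$ by
\[(x,y,0)\mapsto (x,j(x,y))\mapsto (c(x,y),j(x,y))\mapsto (c(x,y),o).\]
Let $h_0=k_3k_2k_1$. Then $h_0(A)=C\times\{o\}$ and $d(\pi h_0,\pi)\leqslant 6\ee$. Let $\omega(x)$ be the $Y$-component of $\kappa^{-1}r(R_1(x))$, so that $\omega(c(x,y))=y$.

\emph{Step 2: Shrinking the fibers over $C$.} We claim that for $0<\eta<1/2$, there exists $K_\eta\in\HH(E)$ such that
\begin{enumerate}[label=(\alph*)]
\item $d(\pi K_\eta,\pi)\leqslant 4\eta$,
\item $K_\eta(x,o)=(x,o)$ for all $x\in C$,
\item $d(K_\eta(x,b),(x,o))\leqslant 4\eta$ for all $x\in C$ and $b\in B_V$.
\end{enumerate}
Define
\[w(b)=\bigl(0,\eta(e(b)-e(o))\bigr)\in B_Z,\qquad \xi(x)=r\bigl([e(o)+\eta^{-1}R_2(x)]\bigr)\in B_V,\]
and let $D=D_{(1-\eta)o}$. We take $K_\eta=k''k'$, where
\[k'(x,b)=(\widehat L_{w(b)}(x),b),\qquad k''(x,b)=\bigl(x,D(G_{[\xi(x)/\eta]}(b))\bigr).\]
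Both maps belong to $\HH(E)$, and (a) holds because $\|w(b)\|\leqslant 2\eta$.

Fix $x\in C$ and $b\in B_V$, and let $x'=\widehat L_{w(b)}(x)$. By Lemma~\ref{tail}, $R_2(x')=\eta(e(b)-e(o))$, so $\xi(x')=b$. Therefore $K_\eta(x,b)=(x',D(v))$, where $v=G_{[b/\eta]}(b)$. If $\|b\|\geqslant\eta$, then $v=\|b\|o$ and $\|D(v)-o\|=\eta(1-\|b\|)$. If $\|b\|<\eta$, then $\|v\|<\eta$ and
\[\|D(v)-o\|\leqslant \|v\|+1-(1-\|v\|)(1-\eta)\leqslant 3\eta.\]
This proves (c). For $b=o$ we have $x'=x$ and $D(v)=o$, which is (b).

\emph{Step 3: Passing to the limit.} Define $h_i=K_{\eta_i}^{-1}h_{i-1}$ for $i\in\nn$, with the numbers $\eta_i$ to be chosen successively. By (b), every $h_i$ agrees with $h_0$ on $A$. By (a), $d(\pi h_i,\pi h_{i-1})\leqslant 4\eta_i$. We take $\eta_i$ so small that $h_{i-1}^{-1}$ maps points at distance at most $5\eta_i$ to points at distance at most $1/i$.

By (c) and the uniform continuity of $K_{\eta_i}$, there is a $\delta_i>0$ such that $K_{\eta_i}$ maps the $2\delta_i$-neighborhood of $C\times B_V$ into the $5\eta_i$-neighborhood of $C\times\{o\}=h_{i-1}(A)$. Since $K_{\eta_i}h_i=h_{i-1}$,
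\[d(\pi h_i(a),C)<2\delta_i\quad\Longrightarrow\quad d(a,A)\leqslant 1/i.\]
We can also arrange that $4\sum_{l\geqslant 1}\eta_l\leqslant\ee$ and $4\sum_{l>i}\eta_l\leqslant \delta_i$ for every $i$. Then $f=\lim\pi h_i$ satisfies $(i)$. It agrees with $\pi h_0$ on $A$, which gives $(ii)$ and $f(A)=C$. Finally, $d(f(a),C)<\delta_i$ implies $d(a,A)\leqslant 1/i$, which gives $(iii)$.
\end{proof}

We next stretch a small neighborhood of $A$ until it contains every point whose $Y$-component is not small. Doing this gradually, we recover $y$ everywhere.

\begin{lemma}\label{key}
For $0<\ee<1/3$, there exist $h\in\HH(S_X\times B_Y\times B_X)$ and a uniformly continuous $g:S_X\to Y$ such that for all $a=(x,y,w)$,
\[\|\pi h(a)-x\|\leqslant 9\ee\qquad\text{and}\qquad \|g(\pi h(a))-y\|\leqslant 9\ee.\]
\end{lemma}

\begin{proof}
Choose $q$ with $1-2^{-1/q}\leqslant\ee$ and an integer $n\geqslant 1/\ee$. Let $(h_i)$, $f$, and $\omega$ be given by Lemma~\ref{thin}. For $a=(x,y,w)\in E$, put
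\[\sigma(a)=1-\|y\|,\qquad \sigma'(a)=d(f(a),f(A)).\]
Since $\|w\|^q\leqslant 1-\|y\|^q$, the distance from $a$ to $(x,\widehat y,0)\in A$ tends to zero uniformly as $\sigma(a)\to0$. Hence so do $\sigma'(a)$ and $\|\omega(f(a))-\widehat y\|$. Conversely, $\sigma(a)\leqslant d(a,A)$ tends to zero uniformly as $\sigma'(a)\to 0$. We can therefore choose $1=s_0>s_1>\cdots>s_n=0$ such that
\begin{align}
\sigma(a)\leqslant s_1&\ \Longrightarrow\ \|\omega(f(a))-\widehat y\|\leqslant 1/n,\label{dir}\\
\min\{\sigma(a),\sigma'(a)\}\leqslant s_i&\ \Longrightarrow\ \max\{\sigma(a),\sigma'(a)\}\leqslant s_{i-1}\qquad(2\leqslant i<n).\label{nest}
\end{align}

Let $\phi:[0,\infty)\to[0,1]$ satisfy $\phi(s_i)=i/n$, be affine between these points, and vanish on $[1,\infty)$. By \eqref{nest}, $|\phi(\sigma(a))-\phi(\sigma'(a))|\leqslant 2/n$. Define the uniformly continuous map
\[g(x)=\phi\bigl(d(x,f(A))\bigr)\,\omega(x).\]
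Then
\begin{equation}\label{rec}
\|g(f(a))-\phi(\sigma(a))\widehat y\|\leqslant \frac4n+\phi(\sigma(a))\|\omega(f(a))-\widehat y\|\leqslant\frac7n\leqslant 7\ee.
\end{equation}
Here we used \eqref{dir} when $\sigma(a)\leqslant s_1$, and $\phi(\sigma(a))\leqslant 1/n$ otherwise.

The map $t\mapsto t'=\phi(1-t)$ is an increasing, piecewise affine homeomorphism of $[0,1]$. For $(x,y,w)\in E$ and $t=\|y\|$, let
\[\Lambda(x,y,w)=\Bigl(x,\ \frac{t'}{t}\,y,\ \Bigl(\frac{1-(t')^q}{1-t^q}\Bigr)^{1/q}w\Bigr).\]
Both scalar factors extend to continuous, strictly positive functions of $t\in[0,1]$, and $\Lambda$ carries the part of $E$ where $\|y\|=t$ onto the part where $\|y\|=t'$. Thus $\Lambda\in\HH(E)$. By \eqref{rec}, $gf\Lambda^{-1}$ is within $7\ee$ of the projection $(x,y,w)\mapsto y$.

Let $J:S_X\times B_Y\times B_X\to E$ be the identity on $S_X$ and the radial homeomorphism of $B_{Y\oplus_\infty X}$ onto $B_V$. It changes $y$ by at most $1-2^{-1/q}\leqslant\ee$. For large $i$, the map $h=J^{-1}h_i\Lambda^{-1}J$ has the required properties.
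\end{proof}

\begin{theorem}\label{absorb}
If $X$ is standard and $B_Y$ is a uniform retract of $B_X$, then
\[S_X\times B_X^\nn\sim S_X\qquad\text{and}\qquad S_X\times B_Y\sim S_X.\]
\end{theorem}

\begin{proof}
We apply Lemma~\ref{bing} to the projection $\pi:S_X\times B_Y\times B_X^\nn\to S_X$. Fix $0<\ee<1/3$ and $n\in\nn$ with $2^{-n}\leqslant \ee$. Let $Y'=Y\oplus_\infty \ell_\infty^n(X)$. Since $X$ is isomorphic to its square, $B_{Y'}=B_Y\times B_X^n$ is a uniform retract of $B_X$.

Apply Lemma~\ref{key} to $Y'$, using coordinate $n+1$ of $B_X^\nn$ as the last factor, and extend $h$ by the identity on the later coordinates. Then $d(\pi h,\pi)\leqslant 9\ee$. If $\pi h(a)$ and $\pi h(b)$ are sufficiently close, the $S_X$-components of $a$ and $b$ differ by at most $19\ee$. Since $g$ is uniformly continuous, so do their $Y'$-components. The coordinates after the $n$th contribute at most $\ee$ to $d(a,b)$. Thus $\pi h$ is a $19\ee$-map, and
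\[S_X\times B_Y\times B_X^\nn\sim S_X.\]
Taking $Y=X$ gives the first assertion. The second follows, since $S_X\times B_Y\sim S_X\times B_X^\nn\times B_Y$.
\end{proof}

\section{The ball and the sphere}\label{sec:sphere}

Theorem~\ref{absorb} with $Y=\rr$ gives $S_X\times[0,1]\sim S_X$. To reach the ball, we collapse one end of this cylinder.

\begin{theorem}\label{sphere}
If $X$ is standard, then $B_X\sim S_X$.
\end{theorem}

\begin{proof}
Let $N=S_X\times B_X^\nn$ and fix a uniform homeomorphism $\theta:N\to S_X$. Since $N\times[0,1]\sim S_X$, it suffices to apply Lemma~\ref{bing} to the surjection
\[\pi:N\times[0,1]\to B_X,\qquad \pi(a,t)=t\theta(a).\]
Fix $0<\ee<1$. We will construct $k\in\HH(N\times[0,1])$ which is the identity on $N\times[\ee,1]$ and satisfies $\operatorname{diam}k(N\times\{0\})\leqslant 4\ee$.

Choose $n$ with $2^{-n}\leqslant\ee$ and let $W=\ell_\infty^n(X)$. The map $k$ will fix the coordinates of $B_X^\nn$ after the $n$th, which contribute at most $\ee$ to any distance. We therefore work with triples $(x,w,t)\in S_X\times B_W\times[0,1]$, where $w=(w_1,\ldots,w_n)$. Let $o$ and $(G_x)_{x\in B_X}$ be given by Lemma~\ref{moves}$(ii)$, and let $\lambda(t)=(1-t/\ee)_+$. Define
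\begin{align*}
k_2(x,w,t)&=\bigl(x,(D_{\ee\lambda(t)x}(w_1),w_2,\ldots,w_n),t\bigr),\\
k_3(x,w,t)&=\bigl(G_{\lambda(t)[w_1/\ee]}(x),w,t\bigr).
\end{align*}
These are uniform homeomorphisms which are the identity for $t\geqslant\ee$, and
\[k_3k_2(x,0,0)=(o,(\ee x,0,\ldots,0),0).\]
Hence there is a $\delta\in(0,1)$ such that $k_3k_2$ maps $S_X\times\delta B_W\times\{0\}$ into the $2\ee$-neighborhood of $(o,0,0)$.

Choose a homeomorphism of the boundary of the rectangle $[0,1]\times[0,\ee]$ which fixes the left and top sides pointwise and maps the bottom side onto $[0,\delta]\times\{0\}$. Extend it to the rectangle by coning from the center, and then to $[0,1]^2$ by the identity. Call the result $(\alpha,\beta)$. Since $\alpha(s,t)=0$ exactly when $s=0$, the formula
\[k_1(x,w,t)=\bigl(x,\alpha(\|w\|,t)\widehat w,\beta(\|w\|,t)\bigr)\]
defines a uniformly continuous map with an inverse of the same form. Now $k=k_3k_2k_1$ is as required.

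Let $h=k^{-1}$. It preserves $N\times[0,\ee]$ and fixes all other points, so $d(\pi h,\pi)\leqslant 2\ee$. Choose $\gamma>0$ such that $\operatorname{diam}k(N\times[0,2\gamma])\leqslant 5\ee$. If $\|\pi h(a)-\pi h(b)\|\leqslant\gamma$, then $h(a)$ and $h(b)$ both lie in $N\times[0,2\gamma]$ or both lie in $N\times[\gamma,1]$. In the first case, $d(a,b)\leqslant 5\ee$. On $N\times[\gamma,1]$, the map $\pi$ has a uniformly continuous inverse. So in the second case, $d(a,b)\leqslant 5\ee$ as soon as $\pi h(a)$ and $\pi h(b)$ are sufficiently close. Thus $\pi h$ is a $5\ee$-map.
\end{proof}

\section{The Lipschitz case}

Let $c_0^+$ denote the set of non-negative sequences in $c_0$. For $z\in c_0$, put
\[\mu_n(z)=\sup_{k\geqslant n}(-z_k).\]
These numbers are non-negative and decrease to $0$. The following map is modeled on Pitman's transformation \cite{P}, which reflects a path in its running extremum.

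\begin{proposition}\label{pitman}
The map
\[P(z)=\Bigl(\mu_1(z),\ \bigl(z_n+\mu_n(z)+\mu_{n+1}(z)\bigr)_{n=1}^\infty\Bigr)\]
is a positively homogeneous bijection of $c_0$ onto $[0,\infty)\times c_0^+$. Both $P$ and $P^{-1}$ are $3$-Lipschitz.
\end{proposition}

\begin{proof}
For real numbers satisfying $y=z+\mu+\mu'$,
\begin{equation}\label{dual}
\mu=\max\{\mu',-z\}\quad\Longleftrightarrow\quad \mu'=\min\{\mu,y\}.
\end{equation}
Indeed, each side says that $\min\{\mu-\mu',z+\mu\}=0$.

Let $P(z)=(t,y)$, and write $\mu_n=\mu_n(z)$. Then $y\in c_0$. Since $\mu_n=\max\{\mu_{n+1},-z_n\}$, \eqref{dual} gives $y_n\geqslant\mu_{n+1}\geqslant 0$ and
\begin{equation}\label{inv}
\mu_n=\min\{t,y_1,\ldots,y_{n-1}\},\qquad z_n=y_n-\mu_n-\mu_{n+1}.
\end{equation}
So $P$ is injective.

Conversely, given $(t,y)\in[0,\infty)\times c_0^+$, define $\mu_n$ and $z_n$ by \eqref{inv}. Since $y_n\to0$, we have $\mu_n\to 0$ and $z\in c_0$. By \eqref{dual}, $\mu_n=\max\{-z_n,\ldots,-z_m,\mu_{m+1}\}$ for all $m\geqslant n$. Letting $m\to\infty$ gives $\mu_n=\mu_n(z)$, and hence $P(z)=(t,y)$. The Lipschitz bounds can be read from the definition of $P$ and from \eqref{inv}.
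\end{proof}

\begin{lemma}\label{half}
Let $F\neq\{0\}$ be a complemented subspace of a Banach space $X$, and let $f:F\times[0,\infty)\to F$ be a positively homogeneous bijection. If $f$ and $f^{-1}$ are Lipschitz (resp.\ uniformly continuous on bounded sets), then $B_X$ and $S_X$ are Lipschitz equivalent (resp.\ uniformly homeomorphic).
\end{lemma}

\begin{proof}
Extending $f$ by the identity on a complement of $F$, we may assume $F=X$. By homogeneity and continuity at $0$, $\|f(x,t)\|$ is comparable to $\|x\|+t$. Define
\[\Phi(x)=\frac{f(x,1-\|x\|)}{\|f(x,1-\|x\|)\|}\qquad(x\in B_X).\]
This is a bijection onto $S_X$, and $\Phi^{-1}(s)=v/(\|v\|+t)$, where $(v,t)=f^{-1}(s)$. Both denominators are bounded away from zero, so $\Phi$ and $\Phi^{-1}$ have the stated regularity.
\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{m1}]
The space $c_0$ is isometric to a standard space. Suppose that $X\neq\{0\}$ is isomorphic to $\ell_p(X)$, and let $U=\ell_1(X)$. Then $U$ is isomorphic to $\ell_1(U)$ and to $U\oplus U$. It has a complemented copy of $\ell_1$, so it is also isomorphic to $\rr\oplus U$. Hence $X'=\ell_1(\rr\oplus_\infty U\oplus_\infty U)$ is standard. By Proposition~\ref{known}$(iv)$, $B_X\sim B_{X'}$ and $S_X\sim S_{X'}$. We may therefore assume that $X$ is standard.

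Now $(i)$ is Theorem~\ref{sphere}. If $B_Y$ is a uniform retract of $B_X$, then by $(i)$ and Theorem~\ref{absorb},
\[B_{X\oplus Y}\sim B_X\times B_Y\sim S_X\times B_Y\sim S_X\sim B_X.\]
The converse holds because $B_Y$ is a uniform retract of $B_X\times B_Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{m2}]
By Sobczyk's theorem, $Y$ is isomorphic to $c_0\oplus Y$. The equivalence follows from Theorem~\ref{m1}$(ii)$ and Proposition~\ref{known}$(ii)$. The listed spaces contain $c_0$, and their balls are AURs by Proposition~\ref{known}$(i)$ and $(iv)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m3}]
Since $[0,\infty)\times c_0^+$ is isometric to $c_0^+$, the first assertion is Proposition~\ref{pitman}. Using it twice, we obtain positively homogeneous Lipschitz equivalences
\[c_0\times[0,\infty)\longrightarrow c_0^+\times[0,\infty)\longrightarrow c_0,\]
and Lemma~\ref{half} applies. Finally, $c_0\otimes e_1\otimes\cdots\otimes e_1$ is a complemented copy of $c_0$ in $\tim_\pi^nc_0$.
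\end{proof}

The next corollary is a form of Pe\l czy\'nski's decomposition principle in which the projections need not be linear.

\begin{corollary}\label{decomp}
Suppose that $X$ and $Y$ both satisfy the hypothesis of Theorem~\ref{m1}, possibly with different exponents. Then $B_X\sim B_Y$ if and only if each ball is a uniform retract of the other. If $X$ and $Y$ are also superreflexive, this holds if and only if each ball embeds uniformly into the other.
\end{corollary}

\begin{proof}
If each ball is a uniform retract of the other, then $B_X\sim B_{X\oplus Y}\sim B_Y$. The converse is clear. For the last statement, an AUR is a uniform retract of every metric space into which it embeds uniformly.
\end{proof}

We also obtain periodic maps of balls without fixed points. For background on this problem, see \cite{GK}.

\begin{corollary}
Suppose that $X$ contains a complemented isomorph of $c_0$ or of $\ell_p$ for some $1\leqslant p<\infty$. Then $B_X\sim S_X$, any point of $B_X$ can be carried to any other by a member of $\HH(B_X)$, and there is an involution $T\in\HH(B_X)$ such that $\inf_{x\in B_X}\|T(x)-x\|>0$. In the case of $c_0$, all of these maps can be taken to be bi-Lipschitz.
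\end{corollary}

\begin{proof}
If $\theta:B_{\ell_p}\to S_{\ell_p}$ is a uniform homeomorphism, Lemma~\ref{half} applies to
\[f(v,t)=(\|v\|+t)\,\theta\Bigl(\frac{v}{\|v\|+t}\Bigr),\qquad f(0,0)=0.\]
For $c_0$, we use Theorem~\ref{m3}. In either case we obtain an equivalence $\Phi:B_X\to S_X$. The maps $x\mapsto Lx/\|Lx\|$, with $L$ a linear automorphism of $X$, are bi-Lipschitz and act transitively on $S_X$. We conjugate these maps, and the map $x\mapsto -x$, by $\Phi$.
\end{proof}

We end with the consequences for tensor products.

\begin{corollary}\label{tensor}
Let $K$ be an infinite, compact, metrizable space and fix $n\in\nn$.
\begin{enumerate}[label=(\roman*)]
\item If $Y\neq\{0\}$ is separable, the ball of $C(K)\tim_\ee Y$ is uniformly homeomorphic to $B_{c_0}$ if and only if $B_Y$ is an AUR.
\item The balls of $\tim_\pi^n c_0$ and $(\tim_\pi^n c_0)\oplus C(K)$ are uniformly homeomorphic.
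\item The ball of $\tim_\pi^n c_0$ is uniformly homeomorphic to $B_{c_0}$ if and only if it is an AUR.
\end{enumerate}
\end{corollary}

\begin{proof}
$(i)$ The space $C(K)\tim_\ee Y=C(K,Y)$ contains $c_0$ and has $Y$ as a complemented subspace. The latter fact gives necessity. If $B_Y$ is an AUR, it is a uniform retract of $B_{c_0}$. Composing functions on $K$ with the two maps which witness this, we see that $B_{C(K,Y)}$ is a uniform retract of $B_{C(K,c_0)}$. Since $C(K,c_0)$ is isomorphic to $C(K\times[0,\omega])$, $B_{C(K,Y)}$ is an AUR, and Corollary~\ref{m2} applies.

$(ii)$ The space $\tim_\pi^nc_0$ is isomorphic to $(\tim_\pi^nc_0)\oplus c_0$, and $B_{c_0}\sim B_{C(K)}$.

$(iii)$ This is a case of Corollary~\ref{m2}.
\end{proof}

\begin{rem}\upshape
By \cite{CD}, $Sz(\tim_\pi^n c_0)=\omega^{\lceil n/2\rceil}$. Corollary~\ref{tensor}$(ii)$ shows that the ball of this space is uniformly homeomorphic to the balls of spaces with arbitrarily large countable Szlenk index, and to the ball of a space which is not Asplund. The asymptotic properties which separate the tensor powers linearly are therefore not invariants of the ball. We do not know whether the ball of $\tim_\pi^nc_0$ is an AUR for any $n\geqslant 2$.
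\end{rem}

\end{document}
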